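# Cones and toral hypersurfaces shared by infinitely many nodal sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two open conditions on a real form $Q$, of any degree in $d\ge3$ variables, each of which implies that the harmonic multiples of $Q$ form a finite-dimensional space. The first is that no plane section of $Q$ has only real roots. It holds for most harmonic $Q$ of high degree, and it leads to a Liouville theorem on varieties that are not cones. The second shows that a smooth convex algebraic cone carrying infinitely many harmonic functions is quadratic. On the flat torus we answer the corresponding question of Bourgain and Rudnick completely, in every dimension.

## 1. Introduction

When do infinitely many linearly independent harmonic functions vanish on the same cone in $\mathbb R^d$? On the unit sphere, this asks whether a fixed hypersurface can lie in the nodal sets of eigenfunctions with arbitrarily large eigenvalue. Bourgain and Rudnick [6] raised that question for flat tori and for $\mathbb S^2$.

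In the plane, one such function always produces infinitely many. In higher dimensions there are infinite families on Coxeter arrangements and on certain circular cones in $\mathbb R^4$ [13]. At the other extreme, Brelot and Choquet [7] showed that a nonconstant nonnegative polynomial divides no nonzero harmonic polynomial.

Most further work concerns quadratic cones, where variables separate. Agranovsky and Krasnov [1] described the quadratic divisors of harmonic polynomials. Greilhuber [10] proved that a generic harmonic quadratic cone carries exactly two independent harmonic functions. Circular cones lead to arithmetic questions on Legendre functions [14, 15], and the zonal case is settled by Deng's proof of Stieltjes' common root conjecture [8]. Our aim is to find conditions that can be tested on a given cone of any degree and that survive perturbation.

Let $d\ge3$, and let $Q$ be a real form (homogeneous polynomial) of degree $n\geq1$. Write $\mathcal C_Q\subseteq\mathbb R^d$ for its zero set and $\mathscr V(Q)$ for the space of harmonic polynomials divisible by $Q$. We say that $Q$ *splits* on a two-dimensional subspace of $\mathbb R^d$ (a *plane*) if its restriction is a product of real linear forms, possibly zero. Put $L_{kl}=x_k\partial_l-x_l\partial_k$.

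**Theorem 1.** *The space $\mathscr V(Q)$ is finite-dimensional if either of the following holds.*

*(a) $Q$ splits on no plane.*

*(b) There are real polynomials $P_{kl}$ of degree less than $n$ such that $\sum_{k<l}P_{kl}L_{kl}Q>0$ on $\mathcal C_Q\cap\mathbb S^{d-1}$.*

Both conditions are open in $Q$. If $\nabla Q\ne0$ on $\mathcal C_Q\setminus\{0\}$, the inequality in (b) holds with $P_{kl}=L_{kl}Q$, which has degree $n$. So (b) only asks for a transversal vector field of lower degree than the spherical gradient.

**Corollary 1.** *Suppose $\mathcal C_Q=\partial K\cup(-\partial K)$, where $K$ is a closed convex cone with nonempty interior containing no line, and $\nabla Q\ne0$ on $\mathcal C_Q\setminus\{0\}$. If $\mathscr V(Q)$ is infinite-dimensional, then $Q$ is quadratic.*

*Remark 1.* Theorem 1 falls short of a classification. It says nothing about indefinite quadratic forms, and we do not settle the question of Bourgain and Rudnick for every curve on $\mathbb S^2$. Quadratic forms do behave differently. Let $Q=\sum c_j(x_j^2-y_j^2)$ on $\mathbb R^{2m}$, and let $\sigma$ exchange $x$ and $y$. The map $h\mapsto\Delta(Qh)$ sends $\sigma$-even forms of degree $2k$ into the smaller space of $\sigma$-odd ones. Hence $\dim\mathscr V(Q)=\infty$ for all $c_j$.

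Condition (a) is the typical one for nodal cones of high degree.

**Theorem 2.** *Among real harmonic forms of degree $n$, those that split on no plane form an open set. Its measure, for the Gaussian measure defined by the inner product of $L^2(\mathbb S^{d-1})$, is at least $1-Ce^{-cn^{1/5}}$, where $C,c>0$ depend only on $d$.*

*Remark 2.* As in [10], the conclusion passes to second order elliptic operators with smooth real coefficients and principal part $\Delta$ at the origin. If a solution has leading Taylor term $Q$, then the germs of solutions vanishing on its zero set form a space of dimension at most $\dim\mathscr V(Q)$.

Condition (a) also controls varieties that are only asymptotically conical. No growth assumption is needed away from the variety.

**Theorem 3.** *Let $\psi$ be a real polynomial whose leading form splits on no plane. There is $N_0$ with the following property. If $u$ is an entire harmonic function, $k\in\mathbb N$, and $|u(z)|\le C(1+|z|)^k$ on $\{z\in\mathbb C^d:\psi(z)=0\}$, then $u$ is a polynomial of degree at most $\max(k,N_0)$.*

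Khavinson and Shapiro [12] conjectured that ellipsoids are the only bounded domains on which entire Dirichlet data always have entire solutions. Render [16] treated algebraic boundaries with definite leading form. He also proved the polynomial version when the leading form has a nonconstant nonnegative factor. Theorem 3 reaches indefinite irreducible leading forms.

**Corollary 2.** *Let $\psi$ be as in Theorem 3, squarefree and of degree at least three. Let $\Omega$ be a bounded domain such that each irreducible factor of $\psi$ vanishes on a piece of hypersurface in $\partial\Omega$. Then some polynomial agrees on $\partial\Omega$ with no entire harmonic function.*

Finally we turn to $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Bourgain and Rudnick [6] settled the case $d=2$. For $d\geq3$ they proved finiteness when the Gauss–Kronecker curvature vanishes nowhere, and they observed that certain cylinders carry infinitely many eigenfunctions. We show that cylinders are the only examples.

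**Theorem 4.** *Let $d\ge2$, and let $\Sigma\subset\mathbb T^d$ be a connected real-analytic hypersurface. Eigenfunctions with arbitrarily large eigenvalue vanish on $\Sigma$ if and only if some eigenfunction vanishes on $\Sigma$ and some nonzero $k\in\mathbb Z^d$ is tangent to $\Sigma$ at every point.*

Flatness matters here. Wu and Xiao [18] found nearly flat analytic metrics on $\mathbb T^2$ with a nongeodesic curve in infinitely many nodal sets.

Section 2 relates vanishing to divisibility and plane sections to null vectors. Section 3 bounds a harmonic function by its values on the null cone. Section 4 proves Theorem 1 and Corollary 1, and Sections 5, 6 and 7 prove Theorems 2, 3 and 4. The idea of working on the complex zero set comes from [6], and El-Hajj and Toth [9] used it for quantum ergodic sequences in planar domains.

## 2. Preliminary observations

Let $p$ be an irreducible real polynomial that changes sign. Then $p$ is irreducible over $\mathbb C$, and it has a real zero with $\nabla p\ne0$ [5, Theorem 4.5.1]. The regular part of its complex zero set is connected. Hence an entire function vanishing on a piece of real hypersurface in $\{p=0\}$ vanishes on the whole complex zero set.

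Suppose $Q$ is a product of distinct factors of this kind, as every real harmonic form is by [7]. Then every polynomial vanishing on $\mathcal C_Q$ is divisible by $Q$. Moreover, a harmonic germ vanishes on a cone exactly when its homogeneous parts do [3]. So whenever $\mathscr V(Q)$ is finite-dimensional, it is the space of all harmonic germs vanishing on $\mathcal C_Q$.

To justify Remark 2, let $u$ be the given solution and $v\neq0$ a solution vanishing on $u^{-1}(0)$. By [4], $v$ has a nonzero leading Taylor term $v_N$, and this term is harmonic. The harmonic form $Q$ takes both signs in every ball about a point $x\in\mathcal C_Q$. For small $t$, the function $t^{-n}u(t\,\cdot)$ therefore has a zero in that ball, and so does $t^{-N}v(t\,\cdot)$. It follows that $v_N(x)=0$, so $v_N\in\mathscr V(Q)$. Filtering by order of vanishing gives the bound.

Write $z\cdot w=\sum z_jw_j$ on $\mathbb C^d$, and let
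$$\mathcal N=\{\eta\in\mathbb C^d:\eta\cdot\eta=0,\ |\eta|=1\}.$$
Its points are the vectors $\zeta=(e+ie')/\sqrt2$ with $e,e'$ real and orthonormal. Thus $O(d)$ acts transitively on $\mathcal N$. The invariant probability measure $d\eta$ is also invariant under $\eta\mapsto e^{i\theta}\eta$.

The complex lines in the span of $e,e'$ are generated by $\zeta+s\bar\zeta$, with $s\in\mathbb C\cup\{\infty\}$. Conjugation acts by $s\mapsto1/\bar s$, and the real lines are those with $|s|=1$. Consequently:

> If $Q$ does not split on the span of $e,e'$, then $s\mapsto Q(\zeta+s\bar\zeta)$ is not identically zero and has a zero with $|s|<1$.

## 3. Harmonic functions and the null cone

Let $\mathcal H_N$ be the space of complex harmonic forms of degree $N$. Its dimension $D_N$ is a polynomial in $N$ of degree $d-2$. In this section, $C$ depends only on $d$. We start from a classical formula.

**Lemma 1.** *For $u\in\mathcal H_N$ and $z\in\mathbb C^d$,*
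$$u(z)=D_N\int_{\mathcal N}u(\eta)\,(z\cdot\bar\eta)^N\,d\eta .$$

*Proof.* For each $\eta$, the map $u\mapsto u(\eta)(z\cdot\bar\eta)^N$ is an endomorphism of $\mathcal H_N$ of trace one. Its average commutes with $O(d)$, so by Schur's lemma it is $D_N^{-1}$ times the identity. ∎

Fix $\zeta=(e_1+ie_2)/\sqrt2$, and identify $\mathbb C^{d-2}$ with the span of $e_3,\dots,e_d$. Write $\eta\in\mathcal N$ as $\alpha\zeta+\beta\bar\zeta+w$ with $w\in\mathbb C^{d-2}$, and put $\kappa(\eta)=1-|\alpha|$.

**Lemma 2.** *We have $|\beta|\le\kappa$ and $|w|^2\le2\kappa$. For all $A,c>0$,*
$$\int_{\mathcal N}(A+c\kappa)^{-d-1}\,d\eta\le C\,c^{2-d}A^{-3}.$$

*Proof.* The equations of $\mathcal N$ read $2\alpha\beta+w\cdot w=0$ and $|\alpha|^2+|\beta|^2+|w|^2=1$. They give $(|\alpha|+|\beta|)^2\le1$ and $|w|^2\le1-|\alpha|^2$, which prove the first two claims.

Lemma 1, applied to $(z\cdot\bar\zeta)^M$ at $z=\zeta$, gives $\int|\alpha|^{2M}d\eta=1/D_M$. Taking $M=\lceil1/t\rceil$ shows that $\{\kappa\le t\}$ has measure at most $Ct^{d-2}$ for $t\le\frac12$. This bound is trivial for larger $t$. The integral is therefore at most
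$$C\int_0^\infty c\,(A+ct)^{-d-2}\,t^{d-2}\,dt\le C\,c^{2-d}A^{-3}.\qquad∎$$

A harmonic function on $\mathbb R^d$ extends to an entire function on $\mathbb C^d$. For such $u$, set
$$\|u\|=\max_{0\le r\le1,\ \eta\in\mathcal N}(1-r)\,|u(r\eta)|.\tag{1}$$
By Lemma 1, $\|u\|>0$ unless $u=0$.

**Lemma 3.** *Let $A,c>0$, and suppose $z\in\mathbb C^d$ satisfies $1-|z\cdot\bar\eta|\ge A+c\kappa(\eta)$ for all $\eta\in\mathcal N$. Then*
$$|u(z)|\le C\,c^{2-d}A^{-1}\|u\|.$$
*In particular, the functions with $\|u\|\le1$ are locally uniformly bounded on the open unit ball of $\mathbb C^d$.*

*Proof.* Let $b_N=\frac12(2N+1)(2N+2)(2N+3)$, the reciprocal of $\int_0^1r^{2N}(1-r)^2dr$. Put $\mathcal K(\tau)=\sum_Nb_ND_N\tau^N$. Forms of different degrees are orthogonal on $\mathcal N$, so Lemma 1 gives
$$u(z)=\int_0^1\!\int_{\mathcal N}u(r\eta)\,\mathcal K(r\,z\cdot\bar\eta)\,(1-r)^2\,d\eta\,dr .$$
Since $b_ND_N$ is a polynomial in $N$ of degree $d+1$, we have $|\mathcal K(\tau)|\le C|1-\tau|^{-d-2}$ in the unit disc. The mean of $|\mathcal K|$ over the circle $|\tau|=\rho$ is thus at most $C(1-\rho)^{-d-1}$.

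Average over $\eta\mapsto e^{i\theta}\eta$, use $1-r\rho\ge\frac12\big((1-r)+(1-\rho)\big)$, and put $x=1-r$. With Lemma 2 this yields
$$|u(z)|\le C\|u\|\int_0^1x\int_{\mathcal N}(x+A+c\kappa)^{-d-1}d\eta\,dx\le C\|u\|\,c^{2-d}\int_0^1\frac{x\,dx}{(x+A)^3}.$$
The last integral is at most $1/A$. For $|z|<1$, take $A=c=(1-|z|)/2$. ∎

## 4. Finiteness: Proof of Theorem 1

### 4.1. Rescaling at a maximum

Under condition (a), a harmonic function that is small on the complex zero set cannot have high frequency. The choice of base point in the following argument imitates Zalcman's lemma [19].

**Proposition 1.** *Suppose $Q$ splits on no plane, and let $\psi_j$ be polynomials converging locally uniformly on $\mathbb C^d$ to $Q$. Let $u_j$ be entire harmonic functions with $\|u_j\|=1$, the maximum in (1) being attained at $(r_j,\eta_j)$. If $|u_j|\le1$ on $\{z\in\mathbb C^d:\psi_j(z)=0,\ |z|\le2\}$, then $\limsup r_j<1$.*

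*Proof.* Suppose instead that $\delta_j=1-r_j\to0$ along a subsequence. Compose $u_j$ and $\psi_j$ with orthogonal maps so that $\eta_j=\zeta$. We may assume these maps converge. This replaces $Q$ by another form that splits on no plane.

For $a,s\in\mathbb C$ and $y\in\mathbb C^{d-2}$, define
$$z_j(a,s,y)=(1-\delta_ja)\zeta+s\bar\zeta+\sqrt{\delta_j}\,y,\qquad v_j=\delta_j\,u_j\circ z_j .$$
Then $|v_j(1,0,0)|=1$. In the coordinates $a'\zeta+s\bar\zeta+y'$, the Laplacian is $2\partial_{a'}\partial_s+\Delta_{y'}$. Hence
$$2\,\partial_a\partial_sv_j=\Delta_yv_j.\tag{2}$$
We reach a contradiction in three steps.

*Step 1: A nonzero limit.* Let
$$T=\operatorname{Re}a-\frac{|y|^2}{1-|s|},\qquad\mathcal D=\{(a,s,y):|s|<1,\ T>0\}.$$
The domain $\mathcal D$ is convex and contains $(1,0,0)$. By Lemma 2,
$$|z_j\cdot\bar\eta|\le|1-\delta_ja|(1-\kappa)+|s|\kappa+\sqrt{2\delta_j\kappa}\,|y| .$$
The last term is at most $\frac12(1-|s|)\kappa+\delta_j|y|^2/(1-|s|)$. On each compact subset of $\mathcal D$ we obtain, for large $j$,
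$$1-|z_j\cdot\bar\eta|\ \ge\ \delta_jT+\tfrac12(1-|s|)\kappa-O(\delta_j^2+\delta_j\kappa)\ \ge\ \tfrac12\delta_jT+\tfrac14(1-|s|)\kappa .$$
Lemma 3 now bounds $v_j$. A subsequence converges locally uniformly to a holomorphic solution $V$ of (2) on $\mathcal D$, with
$$|V(1,0,0)|=1,\qquad|V|\le C\,(1-|s|)^{2-d}\,T^{-1}.\tag{3}$$

*Step 2: The limit vanishes on a slice.* By Section 2, $q(s)=Q(\zeta+s\bar\zeta)$ is not identically zero and has a zero $s_0$ with $|s_0|<1$. Fix $a,y$ with $(a,s_0,y)\in\mathcal D$. The functions $s\mapsto\psi_j(z_j(a,s,y))$ converge to $q$, so by Hurwitz's theorem they have zeros $s_j\to s_0$.

For large $j$ we have $|z_j(a,s_j,y)|\le2$, and therefore $|v_j(a,s_j,y)|\le\delta_j$. Thus $V$ vanishes on the slice $\mathcal D\cap\{s=s_0\}$.

*Step 3: The limit vanishes identically.* Suppose $\partial_s^kV$ vanishes on the slice. By (2), $\partial_s^{k+1}V(a,s_0,y)$ is independent of $a$. By (3) and Cauchy's estimate on a fixed disc about $s_0$, it tends to zero as $a\to+\infty$. Hence it vanishes too. By induction, $V$ vanishes to infinite order on the slice. So $V=0$, contrary to (3). ∎

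### 4.2. Condition (a)

If $0\ne u\in\mathcal H_N$, the maximum in (1) is attained at $r=N/(N+1)$. Proposition 1 with $\psi_j=Q$ therefore gives $N_0$ such that
$$\text{no nonzero }u\in\mathcal H_N\text{ with }N>N_0\text{ vanishes on }\{z\in\mathbb C^d:Q(z)=0\}.\tag{4}$$
Since $\mathscr V(Q)$ is graded, this proves Theorem 1 under condition (a).

### 4.3. Condition (b)

Norms and unmarked integrals in this subsection are taken over $\mathbb S^{d-1}$. The first identity below is the argument of Brelot and Choquet [7], and the second refines it.

**Lemma 4.** *Let $u=Qh$ be a real harmonic form. For every polynomial $P$ of degree less than $n$,*
$$\int PQ\,h^2=0\qquad\text{and}\qquad\int P\,(L_{kl}Q)\,h^2=0 .$$

*Proof.* Let $N=\deg u$. The functions $u$ and $L_{kl}u$ lie in $\mathcal H_N$, so they are orthogonal to all polynomials of lower degree. These include $Ph$ and $PL_{kl}h$. Now use $Qh^2=uh$ and $(L_{kl}Q)h^2=h\,L_{kl}u-u\,L_{kl}h$. ∎

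Next we show that $h^2$ concentrates on the cone as the degree grows.

**Lemma 5.** *If $u_j=Qh_j$ are nonzero real harmonic forms of degrees $N_j\to\infty$, then $\|u_j\|_2/\|h_j\|_2\to0$.*

*Proof.* Otherwise we may assume $\|u_j\|_2=1$ and $\|h_j\|_2\le B$. Let $\lambda_j^2$ be the eigenvalue of $u_j$. A subsequence has a semiclassical measure $\mu$. This is a probability measure on the unit tangent vectors $(x,\xi)$ of the sphere, invariant under the geodesic flow [20, Chapters 5 and 14].

For $\epsilon>0$ we have $\int u_j^2/(Q^2+\epsilon)\le B^2$. Hence $\int Q^{-2}d\mu\le B^2$. By invariance, $Q^{-2}$ is integrable along $\mu$-almost every great circle. Thus $Q$ has no zero on such a circle.

Let $a$ be a real polynomial in the quantities $x_k\xi_l-x_l\xi_k$. Let $A_j$ be the same polynomial in the operators $-i\lambda_j^{-1}L_{kl}$, in some fixed order. It has principal symbol $a$ and preserves $\mathcal H_{N_j}$, so $\int h_jA_ju_j=0$. Substitute
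$$h_j=\frac{Q}{Q^2+\epsilon}\,u_j+\frac{\epsilon}{Q^2+\epsilon}\,h_j,$$
apply the Cauchy–Schwarz inequality, and let $j\to\infty$. This gives
$$\left|\int\frac{aQ}{Q^2+\epsilon}\,d\mu\right|^2\le B^2\int\frac{\epsilon^2a^2}{(Q^2+\epsilon)^2}\,d\mu .$$
Letting $\epsilon\to0$, dominated convergence yields $\int aQ^{-1}d\mu=0$.

The functions $a$ are dense among the continuous functions of an oriented great circle. Using invariance again, the mean of $1/Q$ vanishes on $\mu$-almost every great circle. This is impossible, because $Q$ has constant sign there. ∎

Assume (b), and put $F=\sum P_{kl}L_{kl}Q$. By compactness there are $M,c>0$ with $F+MQ^2\ge c$ on the sphere. For every real harmonic form $u=Qh$, Lemma 4 gives
$$c\,\|h\|_2^2\le\int(F+MQ^2)\,h^2=M\|u\|_2^2 .$$
By Lemma 5, the degrees of such forms are bounded. They span $\mathscr V(Q)$, so Theorem 1 is proved. ∎

### 4.4. Convex cones

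Let $Y=\sum Y_k\partial_k$ be a polynomial vector field of degree at most $n-2$. With $P_{kl}=x_kY_l-x_lY_k$, Euler's identity gives
$$\sum_{k<l}P_{kl}L_{kl}Q=|x|^2\,YQ-n\,(x\cdot Y)\,Q.\tag{5}$$
So (b) holds whenever $YQ>0$ on $\mathcal C_Q\cap\mathbb S^{d-1}$.

*Proof of Corollary 1.* Choose $e$ in the interior of $K$ and a linear form $\ell$ that is positive on $K\setminus\{0\}$. The form $Q$ has no nontrivial zero on $\ker\ell$, so $n$ is even.

Tangent hyperplanes of $\partial K$ support $K$, so they do not contain $e$. Hence $\ell\,\partial_eQ$ has constant nonzero sign on the connected set $\partial K\setminus\{0\}$. Being even, it has the same sign on the opposite cone. If $n\ge4$, we may take $Y=\pm\ell\,\partial_e$ in (5), and $\mathscr V(Q)$ is finite-dimensional. ∎

*Remark 3.* By (5) and Lemma 4, $\int(YQ)h^2=0$. So $\mathscr V(Q)=0$ if $YQ$ is positive on the whole sphere. This applies to all the higher-degree analogues $Q=\sum x_j^n/a_j$, $n\ge3$, of the forms in [10]. Take $Y=\sum a_j\partial_j$ for odd $n$ and $Y=\sum a_jx_j\partial_j$ for even $n$.

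## 5. Random harmonic forms: Proof of Theorem 2

Products of real linear forms make up a closed set of binary forms, and the set of planes is compact. So condition (a) is open.

For an orthonormal pair $(e,e')$, put
$$f(\theta)=Q(e\cos\theta+e'\sin\theta),\qquad G(e,e')=n^{-2}\max_\theta\,\big(ff''-f'^2\big).$$
If $Q$ splits on this plane, then $f$ is a multiple of $\prod\sin(\theta-\phi_i)$. This gives Laguerre's inequality
$$f'^2-ff''=f^2\sum\csc^2(\theta-\phi_i)\ge0 .$$
It therefore suffices to show that, with high probability, $G>0$ everywhere. Normalize the Gaussian form $Q$ to have variance one at each point of the sphere.

**Lemma 6.** *For each pair $(e,e')$, we have $\mathbb P\big(G(e,e')\le1\big)\le Ce^{-cn^{1/5}}$.*

*Proof.* Put $\gamma=d/2-1$ and $t_j=1-2j/n$. The addition theorem and [17, (4.9.19)] give
$$\mathbb E\,f(\theta)f(\theta')=\sum_{j=0}^nw_j\,e^{int_j(\theta-\theta')},\qquad w_j=\binom nj\frac{(\gamma)_j(\gamma)_{n-j}}{(2\gamma)_n}.$$
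The $w_j$ are beta-binomial weights, so $\sum w_j\delta_{t_j}$ converges to the probability measure proportional to $(1-t^2)^{\gamma-1}dt$ on $[-1,1]$. Stirling's formula gives $w_j\le Cn^{-1/2}$. Also, $w_{j+1}-w_j$ has the sign of $(\gamma-1)(n-2j-1)$. Hence the sequence $(w_j)$ has total variation $O(n^{-1/2})$.

Let $X(\theta)=(f,\,f'/n,\,f''/n^2)(\theta)$. Its covariance matrix converges to the Gram matrix $\Gamma$ of $1,it,-t^2$ for the limiting measure, which is positive definite. Summation by parts bounds the covariances between $X(\theta)$ and $X(\theta')$ by $Cn^{-1/2}/|\sin(\theta-\theta')|$.

Take $m=\lfloor n^{1/5}\rfloor$ and consider $(X(l/m))_{l=1}^m$. The off-diagonal blocks of its covariance matrix together have operator norm $O(m^2n^{-1/2})$, which tends to zero. So for fixed $\epsilon\in(0,1)$ and large $n$, this matrix lies between $(1-\epsilon)\Gamma^{\oplus m}$ and $(1+\epsilon)\Gamma^{\oplus m}$. The joint density is then at most $\big(\frac{1+\epsilon}{1-\epsilon}\big)^{3m/2}$ times that of $m$ independent Gaussian vectors with covariance $(1+\epsilon)\Gamma$.

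Such a vector satisfies $X_1X_3-X_2^2>1$ with probability at least some $p>0$ independent of $\epsilon$. Hence
$$\mathbb P\big(G(e,e')\le1\big)\le\Big(\frac{1+\epsilon}{1-\epsilon}\Big)^{3m/2}(1-p)^m .$$
Choose $\epsilon$ small. ∎

By the addition theorem, $\max_{\mathbb S^{d-1}}Q^2$ is at most a sum of $D_n$ squares of independent standard Gaussians. It is therefore at most $2D_n$ outside an event of probability at most $e^{-cn}$. Given this bound, Bernstein's inequality shows that $G$ is Lipschitz with constant at most $CnD_n$.

Choose a net of orthonormal pairs of mesh $(2CnD_n)^{-1}$. Its size is polynomial in $n$. If $G>1$ on the net, then $G>0$ everywhere. Lemma 6 and a union bound complete the proof. ∎

## 6. Varieties that are not cones: Proof of Theorem 3

Let $Q$ be the leading form of $\psi$, of degree $n$, and take $N_0$ from (4). We may assume $k\ge N_0$. After subtracting the Taylor polynomial of degree $k$, we may also assume that $u$ vanishes at the origin to order greater than $k$. We must show that $u=0$.

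Suppose $u$ has a nonzero homogeneous part of degree $N>k$. This part does not vanish identically on $\mathcal N$, so Cauchy's estimate gives $\|u(j\,\cdot)\|\ge cj^N$. Put
$$u_j=\frac{u(j\,\cdot)}{\|u(j\,\cdot)\|},\qquad\psi_j=j^{-n}\psi(j\,\cdot).$$
Then $\psi_j\to Q$, and $u_j=O(j^{k-N})$ on $\{\psi_j=0,\ |z|\le2\}$.

By Proposition 1, the points $r_j\eta_j$, at which $|u_j|\ge1$, stay in a compact subset of the open unit ball. By Lemma 3, a subsequence of $(u_j)$ converges on that ball to a nonzero harmonic function $u_\infty$. This limit vanishes to order greater than $k$ at the origin.

Every zero of $Q$ is a limit of zeros of $\psi_j$, by Hurwitz's theorem on a complex line not contained in $\{Q=0\}$. So $u_\infty$ vanishes on the complex cone $\{Q=0\}$ within the ball. The same is then true of each of its homogeneous parts, which contradicts (4). ∎

*Proof of Corollary 2.* Let $\mathcal P_k$ be the space of polynomials of degree at most $k$, with $k\ge\max(n,N_0)$. Suppose every $f\in\mathcal P_k$ agrees on $\partial\Omega$ with an entire harmonic function $u$.

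Each irreducible factor of $\psi$ has a real zero set of dimension $d-1$, so it changes sign [5, Theorem 4.5.1]. By Section 2, $u=f$ on the complex zero set of $\psi$. Theorem 3 gives $u\in\mathcal P_k$, and then $\psi$ divides $u-f$.

The harmonic polynomials in $\mathcal P_k$ therefore map onto $\mathcal P_k/\psi\mathcal P_{k-n}$. Counting dimensions,
$$\dim\mathcal P_k-\dim\mathcal P_{k-2}\ \ge\ \dim\mathcal P_k-\dim\mathcal P_{k-n}.$$
This is false for $n\ge3$. ∎

## 7. Flat tori: Proof of Theorem 4

We use three known results.

**Theorem A** (Bourgain–Rudnick [6, Theorem 1.3]). *If a real-analytic hypersurface $\Sigma\subset\mathbb T^d$ is not flat, there is a nonempty open cap in $\mathbb S^{d-1}$ with the following property. For $L^2$-normalized eigenfunctions with eigenvalue $\lambda^2$ vanishing on $\Sigma$, the Fourier coefficients with direction in the cap are $O(\lambda^{-N})$ for every $N$.*

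**Theorem B** (observability; see [2]). *For every nonempty open $U\subseteq\mathbb T^d$ there is $C$ such that $\|v\|_{L^2(\mathbb T^d)}\le C\|v\|_{L^2(U)}$ for all eigenfunctions $v$.*

**Theorem C** (reflection of singularities [11, Theorem 24.2.1]). *Let $w$ be an extendible distribution solving the wave equation on one side of $\mathbb R\times\Sigma$, with zero Dirichlet data. If a ray in the wave front set of $w$ meets the boundary transversally, then the reflected ray also lies in the wave front set near that point.*

Reflections in the tangent planes of $\Sigma$ are used in [6] as well. Here they will act on a closed set of directions, which removes the need for a curvature assumption. For $x\in\Sigma$, let $\nu(x)$ be a unit normal and $\rho_x$ the linear reflection in $\nu(x)^\perp$.

### 7.1. An invariant set of directions

Let $u_j$ be normalized eigenfunctions vanishing on $\Sigma$, with eigenvalues $\lambda_j^2\to\infty$. Passing to a subsequence, assume $\lambda_{j+1}\ge2\lambda_j>0$. Call $\omega\in\mathbb S^{d-1}$ *negligible* if the Fourier coefficients of $u_j$ with direction in some neighborhood of $\omega$ are $O(\lambda_j^{-N})$ for every $N$.

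Let $\Xi$ be the closed set of all other directions. It is nonempty, because the sphere is compact and $u_j$ has only polynomially many nonzero coefficients.

**Lemma 7.** *For every $x\in\Sigma$, we have $\rho_x\Xi=\Xi$.*

*Proof.* The distribution $w(t,x)=\sum_je^{i\lambda_jt}u_j(x)$ solves the wave equation and has zero trace on $\mathbb R\times\Sigma$. We claim that
$$\mathrm{WF}(w)=\{(t,x;\tau,\tau\omega):t\in\mathbb R,\ x\in\mathbb T^d,\ \tau>0,\ \omega\in\Xi\}.\tag{6}$$
The inclusion $\subseteq$ follows from the definition of $\Xi$.

For the converse, suppose $(t_0,x_0;1,\omega)\notin\mathrm{WF}(w)$. Choose a Fourier multiplier $a(D_t,D_x)$ of order zero that has small conic support and equals one at high frequencies near the direction $(1,\omega)$. Then
$$a(D)w=\sum_je^{i\lambda_jt}v_j,\qquad v_j=a(\lambda_j,D_x)u_j,$$
is smooth near the closure of a product neighborhood $I\times U$ of $(t_0,x_0)$.

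Integrate it against $\chi(t)e^{-i\lambda_jt}$, where $\chi\in C_c^\infty(I)$ has integral one. Since $|\lambda_j-\lambda_l|\ge\frac12\max(\lambda_j,\lambda_l)$ for $l\ne j$, we find $\|v_j\|_{L^2(U)}=O(\lambda_j^{-N})$ for every $N$. Each $v_j$ is an eigenfunction or zero, so Theorem B gives the same bound on all of $\mathbb T^d$. Thus $\omega$ is negligible, and (6) follows.

Now let $\omega\in\Xi$. If $\omega$ is transversal to $\Sigma$ at $x$, then Theorem C and (6) give $\rho_x\omega\in\Xi$. Otherwise $\rho_x\omega=\omega$. ∎

### 7.2. The group generated by the reflections

**Lemma 8.** *Suppose the normals of $\Sigma$ span $\mathbb R^d$. Then every closed subgroup $H\subseteq O(d)$ containing all $\rho_x$ contains $SO(d)$.*

*Proof.* The Gauss map is not constant, so there is a curve $x(t)$ in $\Sigma$ along which $\nu'(0)\ne0$. The derivative of $\rho_{x(t)}\rho_{x(0)}$ at $t=0$ is $2(\nu'\nu^T-\nu\nu'^T)$. It generates the rotations of the plane spanned by $\nu(0)$ and $\nu'(0)$. Let $W$ be a maximal subspace containing this plane such that $SO(W)\subseteq H$.

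Suppose some $\nu(x)$ lies in neither $W$ nor $W^\perp$. Then $W$ and $\rho_xW$ are distinct hyperplanes of $W'=W+\mathbb R\nu(x)$. The Lie algebra of $H\cap SO(W')$ contains $\mathfrak{so}(\rho_xW)$, so it strictly contains $\mathfrak{so}(W)$. The quotient $\mathfrak{so}(W')/\mathfrak{so}(W)\cong W$ is an irreducible real representation of $SO(W)$. Hence $SO(W')\subseteq H$, contrary to maximality.

Every normal therefore lies in $W$ or $W^\perp$. Since $\Sigma$ is connected, all lie in $W$. Thus $W=\mathbb R^d$. ∎

### 7.3. Conclusion

Suppose the normals of $\Sigma$ span $\mathbb R^d$. Lemmas 7 and 8, applied to the stabilizer of $\Xi$, give $\Xi=\mathbb S^{d-1}$. This contradicts Theorem A. So the space $E$ of vectors tangent to $\Sigma$ at every point is nonzero.

By analyticity, $u_1$ vanishes on $\Sigma+E$. By continuity, it vanishes on $\Sigma+E'$, where $E'\supseteq E$ is the rational subspace that projects onto the closure of $E$ in $\mathbb T^d$. If a vector of $E'$ were somewhere transversal to $\Sigma$, then $u_1$ would vanish on an open set. Hence $E'=E$, and $E$ contains a nonzero integer vector.

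Conversely, let $k\in\mathbb Z^d\setminus\{0\}$ be tangent to $\Sigma$ everywhere, and let an eigenfunction $u$ with eigenvalue $\lambda^2$ vanish on $\Sigma$. Write $u=\sum_mu^{(m)}$, where $u^{(m)}$ collects the frequencies $\xi\in\mathbb Z^d$ with $\xi\cdot k=m$. For $x\in\Sigma$,
$$0=u(x+tk)=\sum_me^{2\pi imt}u^{(m)}(x)\qquad\text{for all }t,$$
so each $u^{(m)}$ vanishes on $\Sigma$.

Choose $m$ with $u^{(m)}\ne0$. For every $l\in\mathbb N$, the function $e^{2\pi il\,k\cdot x}u^{(m)}$ is an eigenfunction vanishing on $\Sigma$, with eigenvalue $\lambda^2+4\pi^2(2lm+l^2|k|^2)$. Its real or imaginary part is a real eigenfunction with the same properties. ∎
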